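\documentclass[11pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Hbf}{\mathbf{H}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

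\begin{document}

\title{The exact order of the Lagrangian Lyapunov exponent\\ in randomly stirred Navier--Stokes flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Lagrangian flow of the Navier--Stokes equations on $\T^d$, $d=2,3$, stirred by white-in-time noise whose Fourier coefficients have size $|k|^{-\alpha}$. Let $\beta=\alpha+1-d/2$. For every $\beta\in(0,1)$ we prove that the top Lyapunov exponent lies between two constant multiples of $\nu^{-(2-\beta)/(1+\beta)}$ as the viscosity $\nu$ tends to zero. This is Batchelor's law for the stretching of material lines, for a fixed forcing and with no logarithmic loss. The bounds are uniform in a hyperviscous regularization, and they hold for the mean exponent after the regularization is removed. For $\beta\ge1$ we obtain bounds that are explicit in $\nu$ but do not match. The proof combines an energy estimate based on wave packets carried by the fluid, local regularity at the dissipation scale, an exact control supported near one particle, and a quantitative form of Furstenberg's criterion.
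\end{abstract}

\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction and outline}

An incompressible velocity field $u_t$ on $\T^d$, $d\in\{2,3\}$, carries fluid particles along the flow
\begin{equation}\label{eq:flow}
\frac{d}{dt}\phi^t(x)=u_t(\phi^t(x)),\qquad \phi^0(x)=x .
\end{equation}
Here $u_t$ will solve the randomly stirred Navier--Stokes equations
\begin{equation}\label{eq:NS}
\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u-\eta\Delta^2u+\dot W,\qquad \dv u=0,
\end{equation}
where $\nu>0$ is the viscosity and the hyperviscosity $\eta\ge0$ serves as a regularization. Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS} proved that, for sufficiently regular noise that is nondegenerate at high frequencies, the top Lyapunov exponent
\[
\lambda=\lim_{t\to\infty}\frac1t\log|D_x\phi^t|
\]
is a strictly positive constant. Their theorem covers $d=2$ with $\eta=0$, and $d=3$ with $\eta>0$. It is proved by contradiction and says nothing about the size of $\lambda$.

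That size was predicted by Batchelor \cite{Batchelor}: material lines should stretch at the rate $(\varepsilon/\nu)^{1/2}$, where $\varepsilon$ is the power supplied to the eddies above the dissipation scale. We prove this law, with matching upper and lower bounds, for an interval of the power-law forcings introduced in the renormalization group theory of turbulence \cite{FNS,DM,YO}.

\subsection{Setup and assumptions}

\subsubsection{Probabilistic framework}

Give $\T^d=(\R/2\pi\mathbb Z)^d$ its normalized Lebesgue measure $\Leb$. Let $(\e_m)$ be an orthonormal basis of the mean-zero divergence-free fields, each element of the form $\sqrt2\,a\sin(k_m\cdot x)$ or $\sqrt2\,a\cos(k_m\cdot x)$ with a unit vector $a\perp k_m$. The noise is $W=\sum_mq_m\e_mW^m$, where the $W^m$ are independent Brownian motions.

\begin{assumption}\label{a:noise}
There are $\Lambda\ge1$ and $\alpha>d/2-1$ such that $\Lambda^{-1}|k_m|^{-\alpha}\le q_m\le\Lambda|k_m|^{-\alpha}$ for all $m$.
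\end{assumption}

We set
\[
\beta=\alpha+1-\tfrac d2>0 .
\]
When $\eta=0$, solutions of the linear equation have just under $\beta$ derivatives in space. The total power $\sum q_m^2$ is finite only when $\beta>1$.

\subsubsection{Well-posedness and stationary measures}

Call $\eta$ \emph{admissible} if $\eta>0$, or if $\eta=0$, $d=2$ and $\beta>1$. Let $\Hbf$ be the space of mean-zero divergence-free $C^1$ fields. For admissible $\eta$ the stochastic convolution is almost surely continuous with values in $\Hbf$, and locally bounded in $C^s$ for every $s<\beta$. After subtracting it, the classical theory \cite{Lions,KS} gives a pathwise unique global solution $u\in C([0,\infty);\Hbf)$ for each $u_0\in\Hbf$. This solution is locally bounded in $C^s$ at positive times. It defines a Markov process, which extends to a Feller process on $L^2$ that enters $\Hbf$ immediately.

In the range of parameters considered below, stationary measures exist by the Krylov--Bogoliubov argument and estimate \eqref{eq:energy}. If $\mu$ is one, then $\mu\times\Leb$ is stationary for the \emph{Lagrangian process} $(u_t,x_t)$, where $x_t=\phi^t(x_0)$. We write $A_t=D_{x_0}\phi^t$.

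\subsection{Statement and discussion of results}

For $0<\nu\le1$ define the dissipation wavenumber
\begin{equation}\label{eq:Knu}
K_\nu=\begin{cases}\nu^{-3/(2+2\beta)},&0<\beta<1,\\ \nu^{-3/4}\log^{1/4}(e/\nu),&\beta=1,\\ \nu^{-3/4},&\beta>1.\end{cases}
\end{equation}
With $\varepsilon=\sum_{|k_m|\le K_\nu}q_m^2$ we have $K_\nu\approx(\varepsilon/\nu^3)^{1/4}$, so Batchelor's rate is $(\varepsilon/\nu)^{1/2}\approx\nu K_\nu^2$.

\begin{theorem}[Size of the Lyapunov exponent]\label{thm:main}
Under Assumption \ref{a:noise} there are $c,C>0$, depending only on $d,\alpha,\Lambda$, with the following property. Let $0<\nu\le1$, let $\eta\le c\,\nu K_\nu^{-2}$ be admissible, and let $\mu$ be an ergodic stationary measure of \eqref{eq:NS}. Then there is a constant $\lambda$ such that $t^{-1}\log|D_x\phi^t|\to\lambda$ almost surely for $\mu\times\Leb$-almost every $(u_0,x)$, and
\begin{equation}\label{eq:main}
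c\,\nu^{-2}K_\nu^{-2\beta}\le\lambda\le C\,\nu K_\nu^2 .
\end{equation}
In particular, for every $\beta\in(0,1)$,
\begin{equation}\label{eq:exact}
c\,\nu^{-\frac{2-\beta}{1+\beta}}\le\lambda\le C\,\nu^{-\frac{2-\beta}{1+\beta}} .
\end{equation}
\end{theorem}

As the constants do not depend on $\eta$, the regularization can be removed. The limiting velocity need not be differentiable, so its gradient along the particle path is understood after integration in time.

\begin{corollary}[The Navier--Stokes equations]\label{cor:limit}
Fix $0<\nu\le1$. Let $(u^n,x^n,A^n)$ be stationary Lagrangian processes as above, with their deformation matrices, for hyperviscosities $\eta_n\downarrow0$. A subsequence converges in law to a triple $(u,x,A)$ with these properties.
\begin{itemize}
\item[(i)] $u$ is a stationary martingale solution of \eqref{eq:NS} with $\eta=0$, and $\dot x_t=u_t(x_t)$.
\item[(ii)] $A$ solves the Young equation $dA=dY\,A$, $A_0=I$. Here $Y_t$ is the limit, as $n\to\infty$, of $\int_0^t\nabla\Delta_{\le n}u_r(x_r)\,dr$, and $\Delta_{\le n}$ are smooth frequency truncations.
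\item[(iii)] $\lambda=\lim_{t\to\infty}t^{-1}\log|A_t|$ exists almost surely, and $\E\lambda$ satisfies \eqref{eq:main}. For $\beta\in(0,1)$ it therefore satisfies \eqref{eq:exact}.
\end{itemize}
\end{corollary}

\begin{remark}[Earlier work]
The theorem of \cite{BBPS} assumes $\alpha>5d/2$. Theorem \ref{thm:main} allows every $\alpha>d/2-1$. This is the whole range in which \eqref{eq:flow} is a classical ODE: for $\alpha\le d/2-1$ the gradient of the stochastic convolution has infinite variance even when $\eta>0$.

In two dimensions, positivity of $\lambda$ has since been proved for finitely many forced modes by Cooperman and Rowan \cite{CR}, for bounded degenerate noise by Nersesyan, Zhang and Zhou \cite{NZZ}, and for mildly degenerate noise by Chen and Zheng \cite{CZ}. See \cite{ACF} for mixing with forcing that is smooth in time. These works fix $\nu$. Quantitative lower bounds are known for finite-dimensional diffusions \cite{BBPS2,LLZ}. We know of no published lower bound in terms of $\nu$ for the exponent of \eqref{eq:flow}--\eqref{eq:NS}.
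\end{remark}

\begin{remark}[What is not proved]
For $\beta\ge1$ the two sides of \eqref{eq:main} differ. At $\beta=1$, the forcing of \cite{YO}, they are $\nu^{-1/2}\log^{\mp1/2}(e/\nu)$. For $\beta>1$ they are $\nu^{3\beta/2-2}$ and $\nu^{-1/2}$. Thus Batchelor's law for smooth large-scale forcing remains open.

We need every mode to be forced, whereas \cite{BBPS} allows finitely many exceptions, and we treat almost every initial condition. In Corollary \ref{cor:limit} we claim neither that $\lambda$ is deterministic nor that the particle path is determined by $u$ and $x_0$.
\end{remark}

\section{Outline of the proofs}\label{sec:outline}

The whole argument takes place at the dissipation scale. In the corresponding units the noise is weak, but the torus is very large and the velocity itself may be very large. Every estimate must therefore be independent of the volume and invariant under Galilean transformations. In this section we state the ingredients and deduce Theorem \ref{thm:main} from them. Further notation is collected in Section \ref{subsec:notation}.

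\subsection{Passing to the dissipation scale}

Let $K=K_\nu/\sigma$, where $\sigma\in(0,1)$ is a small constant to be chosen. Measure length in units of $1/K$ and time in units of $1/(\nu K^2)$. Then \eqref{eq:NS} becomes
\begin{equation}\label{eq:scaled}
du+\big(Lu+\Pi\dv(u\otimes u)\big)dt=dW,\qquad L=-\Delta+h\Delta^2,\qquad h=\eta K^2/\nu,
\end{equation}
on $\T_K=(\R/2\pi K\mathbb Z)^d$, with $\Pi$ the Leray projection. We assume $h\le1$, which is the hypothesis on $\eta$. The wave vectors are now $\xi_m=k_m/K$. The noise coefficients are multiplied by $\nu^{-3/2}K^{-2}$, and we keep the name $q_m$ for them. These units are used from here on.

Write $W=\sum_{j\ge0}W_j$, where $W_0$ contains the modes with $|\xi_m|\le1$ and $W_j$ those with $2^{j-1}<|\xi_m|\le2^j$. Let $\cE_j$ be the sum of $q_m^2$ over the modes of $W_j$. Assumption \ref{a:noise} and \eqref{eq:Knu} give
\begin{equation}\label{eq:spectrum}
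\cE_j\lesssim\sigma^22^{2j(1-\beta)},\qquad q_m^2\gtrsim\tau_0^2K^{-d}(1+|\xi_m|)^{-2\alpha},\qquad \tau_0^2:=\nu^{-3}K^{-2-2\beta}\le\sigma^2 .
\end{equation}
Once $\sigma$ is fixed, \eqref{eq:main} is the assertion that $\tau_0^2\lesssim\lambda\lesssim1$. For $\beta<1$ we have $\tau_0=\sigma^{1+\beta}$, which is why the bounds then match.

We fix three exponents:
\[
\gamma=\tfrac12\min(\beta,1),\qquad \kappa=\tfrac12+\tfrac\gamma4,\qquad s\notin\mathbb Z\ \text{ with }\ \max(0,\alpha-1)<s<\beta .
\]
Such an $s$ exists because $d<4$.

\subsection{A quantitative Furstenberg criterion}

Let $z_{n+1}=T(z_n,\omega_n)$ be a Markov chain on a standard Borel space, driven by independent $\omega_n$ with common law $\P$ on $\Omega$, and started from a stationary law $\bar\mu$. Let $A(z,\omega)\in SL_d(\R)$ be measurable, and put $A^{(n)}=A(z_{n-1},\omega_{n-1})\cdots A(z_0,\omega_0)$. Fix a Hilbert--Schmidt orthonormal basis $M_1,\dots,M_D$ of the symmetric traceless matrices, so that $D\le5$. Let $\epsilon_1$ be a small absolute constant.

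\begin{definition}
A state $z$ is \emph{$\tau$-steerable} if there are measurable maps $S_1,\dots,S_D:\Omega\to\Omega$ such that
\begin{itemize}
\item[(a)] $|\P(S_i^{-1}F)-\P(F)|\le1/20$ for every $i$ and every event $F$;
\item[(b)] with probability at least $3/4$, for every $i$,
\[
T(z,S_i\omega)=T(z,\omega),\qquad |A(z,\omega)^{-1}A(z,S_i\omega)-I-\tau M_i|\le\epsilon_1\tau .
\]
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:criterion}
There is $c_1>0$ such that, if $0<\tau\le\epsilon_1$ and $G$ is a measurable set of $\tau$-steerable states, then for all $n$,
\[
\P\big(\log|A^{(n)}|<c_1\tau^2n\big)\le2\bar\mu(G^c)+e^{-c_1\tau^2n}.
\]
\end{proposition}

Nothing is required of the states outside $G$. This matters, since we can describe the fluid only near a typical particle.

\subsection{The fluid near a typical particle}

Fix an even function $J\in C_c^\infty(B_1)$ with $\int J=1$. The following a priori estimate replaces the energy balance, both sides of which are infinite when $\beta\le1$.

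\begin{proposition}\label{prop:apriori}
For every sufficiently small $\theta>0$ there is $\sigma_0(\theta)\in(0,\theta]$ such that, if $\sigma\le\sigma_0(\theta)$, every stationary solution of \eqref{eq:scaled} satisfies
\begin{gather}
\E\fint|u(x+y)-u(x)|^2dx\lesssim\theta^2\big(|y|^2+|y|^{2\gamma}\big),\qquad y\in\R^d,\label{eq:A1}\\
\E\fint\Big(\|u(x+\cdot)-J*u(x)\|_{L^4(B_8)}^2+\inf_{a\ \mathrm{affine}}\|p(x+\cdot)-a\|_{L^2(B_8)}\Big)dx\lesssim\theta^2 .\label{eq:A2}
\end{gather}
\end{proposition}

In the next two statements $\sigma\le\sigma_0(\theta)$, the pair $(u_0,x_0)$ has law $\mu\times\Leb$ with $\mu$ stationary, and $\epsilon>0$ is below a fixed small constant. The velocity seen by the particle is
\[
U_t(y)=u_t(x_t+y)-u_t(x_t).
\]

\begin{proposition}\label{prop:cocycle}
We have $\E\sup_{t\le1}\log|A_t|\lesssim1$ and $\P(\sup_{t\le1}|A_t-I|>\epsilon)\lesssim\theta/\epsilon$.
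\end{proposition}

\begin{proposition}\label{prop:regular}
We have $\P(\sup_{t\le1}\|U_t\|_{C^s(B_1)}>\epsilon)\lesssim\theta/\epsilon$.
\end{proposition}

\subsection{Exact control and ergodicity}

Where $U$ is small, we can deform the neighborhood of the particle without moving the particle, and leave no trace in the final velocity. Write $\cC^s=L^\infty([0,1];C^s(\R^d))$, and fix a nonnegative $\vartheta\in C_c^\infty(0,1)$ with $\int\vartheta=1$.

\begin{proposition}\label{prop:control}
Let $0<\tau\le\epsilon$ with $\epsilon$ small, let $M$ be traceless with $|M|\le1$, and let $V$ be a vector field with $\|V\|_{\cC^s}\le\epsilon$ and $V(t,0)=0$. There are fields $w\in C([0,1];C^1)$ and $f$, supported in $B_{3/4}$ and depending measurably and nonanticipatively on $V$, such that
\begin{gather}
\partial_tw+Lw+\dv(V\otimes w+w\otimes V+w\otimes w)=f+\nabla q,\qquad\dv w=0,\label{eq:control}\\
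w(0,\cdot)=w(1,\cdot)=0,\qquad w(t,0)=0,\qquad|\nabla w(t,0)-\tau\vartheta(t)M|\lesssim\epsilon\tau,\qquad\|f\|_{\cC^{s+1}}\lesssim\tau,\notag
\end{gather}
where $q$ is a compactly supported distribution.
\end{proposition}

The point is that $f$ has two more derivatives than the term $w\cdot\nabla V$ in the equation. That term is too rough to be cancelled by a Cameron--Martin shift.

\begin{proposition}\label{prop:ergodic}
If $\mu$ is ergodic, then so is $\mu\times\Leb$.
\end{proposition}

\subsection{Proof of Theorem \ref{thm:main}}

Fix $\epsilon>0$ small. Let $\cR$ be the event that $\|U_t\|_{C^s(B_1)}\le\epsilon$ and $|A_t-I|\le\epsilon$ for all $t\le1$. By Propositions \ref{prop:cocycle} and \ref{prop:regular} we can fix $\theta\le\epsilon$ and $\sigma=\sigma_0(\theta)$ so that $\P(\cR^c)\le1/20$.

Since $\det A_t=1$, we have $|A_t^{-1}|\le|A_t|^{d-1}$. Proposition \ref{prop:cocycle} and Kingman's theorem therefore show that $\lambda$ exists almost surely and that $\E\lambda\le\E\log|A_1|\lesssim1$. By Proposition \ref{prop:ergodic}, $\lambda$ is constant.

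For the lower bound, apply Proposition \ref{prop:criterion} to $z_n=(u_n,x_n)$, with $\omega_n$ the noise increments on $[n,n+1]$. Let $G=\{z:\P(\cR\mid z_0=z)\ge3/4\}$. By Markov's inequality, $(\mu\times\Leb)(G^c)\le1/5$. We claim that each $z\in G$ is $\tau$-steerable with $\tau=c_2\tau_0$, for a small constant $c_2$.

Take $\chi\in C_c^\infty(B_1)$ equal to one near $\overline B_{3/4}$. Apply Proposition \ref{prop:control}, with $C\epsilon$ in place of $\epsilon$, to $M=M_i$ and the adapted field
\[
V_t=\chi\,U_t\,\mathbf 1\{\|U_t\|_{C^s(B_1)}\le\epsilon\}.
\]
Let $S_i$ add $\int_0^tg_m(r)\,dr$ to $W^m_t$, where $g_m(t)=q_m^{-1}\fint f(t,x-x_t)\cdot\e_m(x)\,dx$. As $f$ is supported in $B_1$, its unnormalized $H^\alpha$ norms on $\T_K$ and on $\R^d$ are comparable uniformly in $K$. This is clear for integer orders and follows in general by interpolation. Since $\alpha<s+1$, \eqref{eq:spectrum} gives
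\[
\sum_m|g_m(t)|^2\lesssim\tau_0^{-2}\|f(t)\|_{H^\alpha(\R^d)}^2\lesssim\tau_0^{-2}\|f\|_{\cC^{s+1}}^2\lesssim c_2^2 .
\]
By Girsanov's theorem and Pinsker's inequality, an adapted shift with $\int_0^1|g|^2dt\le a$ changes the probability of any event by at most $\sqrt a/2$. So (a) holds for $c_2$ small.

On $\cR$ we have $V=U$ on the support of $w$. Put $u_t'(x)=u_t(x)+w(t,x-x_t)$. The term $-\dot x_t\cdot\nabla w$ in $\partial_tu'$ cancels the part $u_t(x_t)\cdot\nabla w$ of the nonlinearity. By \eqref{eq:control}, $u'$ thus solves \eqref{eq:scaled} with the additional force $\Pi f(t,\cdot-x_t)$, which has mean zero. By uniqueness, $u'$ is the solution driven by $S_i\omega$. Since $w(1,\cdot)=0$ and $w(t,0)=0$, we have $u_1'=u_1$ and $x_t'=x_t$. Finally, $B_t=A_t^{-1}A_t'$ solves
\[
\dot B=A_t^{-1}\,\nabla w(t,0)\,A_t\,B,\qquad B_0=I,
\]
so $|B_1-I-\tau M_i|\lesssim\epsilon\tau$. This is (b), provided that $\epsilon$ was chosen small.

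Proposition \ref{prop:criterion} now yields
\begin{equation}\label{eq:finite}
\P\big(\log|A_n|\ge c_1\tau^2n\big)\ge\tfrac35-e^{-c_1\tau^2n}.
\end{equation}
Hence $\lambda\ge c_1c_2^2\tau_0^2$. Multiplying both bounds by $\nu K^2$ gives \eqref{eq:main}. \qed

\subsection{A guide to notation}\label{subsec:notation}

\begin{itemize}
\item Implicit constants depend only on $d,\alpha,\Lambda$ and on fixed choices such as $s$ and cutoff functions. They never depend on $K$ or on $h\in[0,1]$. In Sections \ref{sec:apriori}--\ref{sec:control} they do not depend on $\sigma,\theta,\epsilon$ either.
\item Functions on $\T_K$ are regarded as periodic functions on $\R^d$. The norm $\|\cdot\|$ is the $L^2(\T_K)$ norm for normalized measure. Norms on balls are not normalized. We write $[\,\cdot\,]_\kappa$ for the H\"older seminorm in time.
\item $\Delta_j$, $j\ge0$, are inhomogeneous Littlewood--Paley blocks. We put
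\[
\ell_j=2^{2j}+h2^{4j},\qquad \rho_j(y)=2^{jd}(1+2^j|y|)^{-d-3}.
\]
\item For divergence-free $a$, our convention is $\dv(a\otimes b)=a\cdot\nabla b$.
\end{itemize}

\section{Positive Lyapunov exponents for cocycles over Markov chains}

We prove Proposition \ref{prop:criterion}. The method of averaging a unitary representation goes back to Virtser \cite{Virtser}; see Goldsheid \cite{Goldsheid} for Markov-dependent matrices and for its history.

\begin{proof}[Proof of Proposition \ref{prop:criterion}]
For $A\in SL_d(\R)$ and $v\in\mathbb S^{d-1}$ write $A\cdot v=Av/|Av|$. This map has Jacobian $|Av|^{-d}$. Hence
\[
\pi(A)\xi(v)=|Av|^{-d/2}\xi(A\cdot v)
\]
is unitary on $\mathcal H=L^2(\mathbb S^{d-1})$, with normalized measure, and $\pi(AB)=\pi(B)\pi(A)$. On $L^2(\bar\mu;\mathcal H)$ define $\cT\xi(z)=\E\,\pi(A(z,\omega))\xi(T(z,\omega))$.

Fix a Borel $\xi$, and a state $z\in G$ with $\E\|\xi(T(z,\omega))\|_{\mathcal H}^2<\infty$. Put
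\[
X(\omega)=\pi(A(z,\omega))\xi(T(z,\omega)),\qquad\zeta=\E X=\cT\xi(z),\qquad\Sigma^2=\E\|X-\zeta\|_{\mathcal H}^2 .
\]
By Chebyshev's inequality, $\|X-\zeta\|_{\mathcal H}\le10\Sigma$ with probability at least $0.99$. By (a), the same holds for each $X\circ S_i$ with probability at least $0.94$. So there is an $\omega$ at which all these bounds and (b) hold. For this $\omega$ we have $X(S_i\omega)=\pi(g_i)X(\omega)$ with $|g_i-I-\tau M_i|\le\epsilon_1\tau$. Therefore
\begin{equation}\label{eq:almostinv}
\|\pi(g_i)\zeta-\zeta\|_{\mathcal H}\le20\Sigma\qquad\text{for all }i.
\end{equation}

Let $\varphi_i(v)=v\cdot M_iv$. For orthogonal unit vectors $v,v'$ we have $\sum_i(v'\cdot M_iv)^2=1/2$. If $\epsilon_1$ is small, it follows that
\[
\sum_i\big(\varphi_i(g_i\cdot v)-\varphi_i(v)\big)=2\tau\sum_i\big(|M_iv|^2-(v\cdot M_iv)^2\big)+O(\epsilon_1\tau)=(d-1)\tau+O(\epsilon_1\tau)\ge\frac\tau2 .
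\]
Integrate against $|\zeta|^2$, and use $\int\varphi_i|\zeta|^2=\int\varphi_i(g_i\cdot v)|\pi(g_i)\zeta|^2$ and \eqref{eq:almostinv}:
\[
\frac\tau2\|\zeta\|_{\mathcal H}^2\le\sum_i\int\varphi_i(g_i\cdot v)\big(|\zeta|^2-|\pi(g_i)\zeta|^2\big)\le200\,\Sigma\,\|\zeta\|_{\mathcal H}.
\]
Thus $\Sigma^2\ge c\tau^2\|\zeta\|_{\mathcal H}^2$ with $c=400^{-2}$. Since $\E\|X\|_{\mathcal H}^2=\|\zeta\|_{\mathcal H}^2+\Sigma^2$, we obtain
\[
\big(1+c\tau^2\mathbf 1_G(z)\big)\|\cT\xi(z)\|_{\mathcal H}^2\le\E\|\xi(T(z,\omega))\|_{\mathcal H}^2 .
\]
For $z\notin G$ this holds by Jensen's inequality. By stationarity, $(1+c\tau^2\mathbf 1_G)^{1/2}\cT$ is a contraction of $L^2(\bar\mu;\mathcal H)$.

Apply its $n$th power to the constant function $1$ and pair the result with $1$. With $N_n=\#\{j<n:z_j\in G\}$, this gives
\[
\E\Big[(1+c\tau^2)^{N_n/2}|A^{(n)}|^{-d/2}\Big]\le\E\Big[(1+c\tau^2)^{N_n/2}\fint|A^{(n)}v|^{-d/2}dv\Big]\le1 .
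\]
Also $\P(N_n<n/2)\le2\bar\mu(G^c)$. The proposition follows from Markov's inequality.
\end{proof}

\section{An energy estimate with wave packets}\label{sec:apriori}

The usual way to treat rough noise is to subtract a damped stochastic convolution, as in \cite{Flandoli}. The resulting energy estimate involves the supremum of that convolution and the size of the velocity, and both grow with the volume. We subtract instead a sum of wave packets that ride on the fluid particles. The noise feeding each packet is switched off before the packet becomes large.

\begin{proof}[Proof of Proposition \ref{prop:apriori}]
Start \eqref{eq:scaled} from a fixed $u_0\in\Hbf$. Let $X_t^a$, $a\in\R^d$, be its flow lifted to $\R^d$. The map $a\mapsto X^a_t$ preserves Lebesgue measure.

\emph{Step 1: the packets.} Fix $j\ge1$ and put $R_j=\theta2^{-j\gamma}$. The martingale $B_t^a=\int_0^tdW_j(r,X_r^a)$ has quadratic variation at most $2\cE_j$ per unit time. Divide time into intervals of length $1/\ell_j$. Call $a$ \emph{active} at time $t$ if, since the start of the current interval, $B^a$ has stayed at distance less than $R_j$ from its value at that start. Put $d\widetilde B^a=\mathbf 1_{\{a\text{ active}\}}dB^a$.

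Let $\Gamma_j(t)\subset\T_K$ be the set of positions of the inactive particles. The exponential martingale inequality and \eqref{eq:spectrum} give
\begin{equation}\label{eq:inactive}
\E\Leb(\Gamma_j(t))\lesssim\exp(-cR_j^2\ell_j/\cE_j)\le\exp\big(-c'\theta^2\sigma^{-2}2^{2j(\beta-\gamma)}\big).
\end{equation}

Let $\widetilde\Delta_j$ be a smooth multiplier with values in $[0,1]$, supported where $|\xi|\approx2^j$ and equal to one on the modes of $W_j$. Let $\mathcal G_j(t,\cdot)$ be the kernel of $e^{-tL}\Pi\widetilde\Delta_j$ on $\R^d$. Define
\[
\zeta_j^a(t,y)=\int_0^t\mathcal G_j(t-r,y)\,d\widetilde B_r^a,\qquad Z_j(t,x)=\int_{\R^d}\zeta_j^a(t,x-X_t^a)\,da .
\]
On each time interval the increments of $\widetilde B^a$ from the left endpoint are at most $R_j$. Integrate by parts on each interval, use \eqref{eq:kernel}, and sum a geometric series. This gives the \emph{deterministic} bounds
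\[
|\nabla^n\zeta_j^a(t,y)|\lesssim_nR_j2^{jn}\rho_j(y),\qquad\|Z_j\|_{L^\infty}\lesssim R_j .
\]
Each $Z_j$ is periodic and divergence-free, with frequencies $|\xi|\approx2^j$. Hence $Z=\sum_{j\ge1}Z_j$ satisfies $\|Z\|_{C^\gamma}\lesssim\theta$.

\emph{Step 2: the equation.} We have
\[
d\big[\zeta_j^a(t,x-X_t^a)\big]=-\big(L\zeta_j^a+u(X_t^a)\cdot\nabla\zeta_j^a\big)dt+\mathcal G_j(0,x-X_t^a)\,d\widetilde B_t^a .
\]
Integrate in $a$, using the stochastic Fubini theorem and the invariance of Lebesgue measure. The result is
\[
dZ_j+\big(LZ_j+u\cdot\nabla Z_j-\dv F_j\big)dt=dW_j-dN_j,\qquad dN_j=\Pi\widetilde\Delta_j\big(\mathbf 1_{\Gamma_j(t)}\,dW_j\big),
\]
where
\[
F_j(t,x)=\int_{\R^d}\big(u(x)-u(X_t^a)\big)\otimes\zeta_j^a(t,x-X_t^a)\,da .
\]
So $v=u-Z$ solves, with $F=\sum_jF_j$,
\begin{equation}\label{eq:v}
dv+\big(Lv+\Pi\dv(u\otimes v+F)\big)dt=dW_0+\sum_{j\ge1}dN_j,\qquad v_0=u_0 .
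\end{equation}

The noises on the right are driven by disjoint sets of Brownian motions. Their expected quadratic variation in $L^2$ per unit time is at most
\[
\cE_0+2\sum_{j\ge1}\cE_j\,\E\Leb(\Gamma_j(t)).
\]
By \eqref{eq:inactive} and $\gamma<\beta$, this is at most $\theta^2$ when $\sigma\le\sigma_0(\theta)$. Moreover $u\otimes v+F$ is almost surely bounded on bounded time intervals. The linear theory therefore shows that $v\in L^2_{\rm loc}H^1$ and that It\^o's formula applies to $\|v\|^2$.

\emph{Step 3: energy.} Only increments of $u$ appear in $F_j$. From $\|u-u(\cdot-y)\|\lesssim|y|\,\|\nabla v\|+\theta$ we get
\[
\|F_j\|\lesssim R_j\int\rho_j(y)\|u-u(\cdot-y)\|\,dy\lesssim R_j(\|\nabla v\|+\theta).
\]
Thus $\|F\|\lesssim\theta\|\nabla v\|+\theta^2$. For small $\theta$, the viscosity absorbs this term. The transport term contributes nothing to the energy. After localizing the martingale part by stopping times, we obtain
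\begin{equation}\label{eq:energy}
\int_0^T\E\|\nabla v_t\|^2dt\le\|u_0\|^2+C\theta^2T .
\end{equation}

\emph{Step 4: conclusion.} Let $\mathcal F(u)$ be the spatial average in \eqref{eq:A2}, or the one in \eqref{eq:A1} divided by $|y|^2+|y|^{2\gamma}$. We claim that
\begin{equation}\label{eq:Fbound}
\mathcal F(u)\lesssim\|\nabla v\|^2+\theta^2 .
\end{equation}
For \eqref{eq:A1} this is immediate. For the first term of \eqref{eq:A2} it follows from the Sobolev--Poincar\'e inequality. For the pressure, write $p=p_1+p_2+p_3$ with
\[
-\Delta p_1=\partial_iv_k\,\partial_kv_i,\qquad-\Delta p_2=2\dv(Z\cdot\nabla v),\qquad-\Delta p_3=\partial_i\partial_k(Z_iZ_k).
\]
Then $\|\nabla p_2\|\lesssim\theta\|\nabla v\|$ and $\|p_3\|\lesssim\theta^2$. The div--curl estimate of Coifman, Lions, Meyer and Semmes \cite{CLMS} gives $\fint|\nabla^2p_1|\lesssim\|\nabla v\|^2$. Its periodic version follows by applying the whole-space statement to a compactly supported divergence-free field that equals $v$ on a few periods. The constant is independent of $K$ by scaling. Since $W^{2,1}(B_8)\subset L^2(B_8)$, this proves \eqref{eq:Fbound}.

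By \eqref{eq:energy} and \eqref{eq:Fbound}, for every $n$,
\[
\frac1T\int_0^T\E\min(\mathcal F(u_t),n)\,dt\le\min\big(C\|u_0\|^2/T+C\theta^2,\ n\big).
\]
Integrate over $u_0$ against a stationary measure, then let $T\to\infty$ and $n\to\infty$.
\end{proof}

\section{The linearized flow}\label{sec:cocycle}

When $\beta\le1$, the variance of $\nabla u$ diverges as $h\to0$. The matrix $A_t$ stays under control because of oscillation in time.

\begin{proof}[Proof of Proposition \ref{prop:cocycle}]
The position $x_t$ is uniformly distributed and independent of $u$. So \eqref{eq:A1} gives
\begin{equation}\label{eq:Umoment}
\E\int\rho_j(y)|U_t(y)|^2dy\lesssim\theta^22^{-2j\gamma}.
\end{equation}
The field $\tilde u_t=u_t(x_t+\cdot)$ solves
\[
d\tilde u+\big(L\tilde u+\Pi\dv(U\otimes U)\big)dt=dW(t,x_t+\cdot).
\]
Let $Z^x$ solve the same equation without the quadratic term, with $Z^x_0=0$.

We have $dA=dY\,A$, where $Y=\sum_{j\ge0}Y_j$ and $Y_j(t)=\int_0^t\nabla\Delta_ju_r(x_r)\,dr$. Split $Y_j=Y_j'+Y_j''$ by setting $Y_0''=0$ and
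\[
Y_j''(t)=\int_0^t\nabla\Delta_jZ_r^x(0)\,dr,\qquad j\ge1 .
\]
Then $|\dot Y_0'|\lesssim\int\rho_0|U_t|$. For $j\ge1$, Duhamel's formula and \eqref{eq:kernel} give
\[
|\dot Y_j'(t)|\lesssim2^je^{-c\ell_jt}\int\rho_j|U_0|+2^{2j}\int_0^te^{-c\ell_j(t-r)}\int\rho_j|U_r|^2\,dr .
\]
By \eqref{eq:Umoment} and Lemma \ref{lem:convolution}, on $[0,1]$,
\begin{equation}\label{eq:Yj}
\E\int_0^1|\dot Y_j'|\,dt\lesssim\theta2^{-j\gamma},\qquad\big(\E[Y_j'']_\kappa^2\big)^{1/2}\lesssim\sigma2^{-j(\beta-\gamma)} .
\end{equation}
Summing in $j$, we get $Y=Y'+Y''$ with $\E\int_0^1|\dot Y'|\lesssim\theta$ and $\E[Y'']_\kappa^2\lesssim\theta^2$.

Consider an interval $[t_1,t_2]$ on which $r=[Y'']_\kappa(t_2-t_1)^\kappa$ is below a small constant. Let $B$ solve $dB=dY''B$, $B_{t_1}=I$. Since $\kappa>1/2$, Young's inequality (see \cite{FV}) gives
\[
[B]_\kappa\le[Y'']_\kappa\big(\sup|B|+C(t_2-t_1)^\kappa[B]_\kappa\big),
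\]
and hence $\sup|B-I|\lesssim r$. The matrix $B^{-1}A$ solves a linear ODE with coefficient $B^{-1}\dot Y'B$. Therefore
\[
\sup_{[t_1,t_2]}|A_tA_{t_1}^{-1}-I|\le(1+Cr)\exp\Big(C\int_{t_1}^{t_2}|\dot Y'|\Big)-1 .
\]
Taking $[t_1,t_2]=[0,1]$ and using Markov's inequality gives the second assertion. In general, cut $[0,1]$ into $C(1+[Y'']_\kappa^{1/\kappa})$ such intervals. Then
\[
\sup_{t\le1}\log|A_t|\lesssim1+[Y'']_\kappa^{1/\kappa}+\int_0^1|\dot Y'|\,dt .
\]
As $1/\kappa<2$, the first assertion follows.
\end{proof}

\section{Local regularity near a typical particle}\label{sec:regularity}

We follow Vasseur \cite{Vasseur} in moving with the mollified velocity and controlling the pressure modulo affine functions. We need a regularity criterion of the type proved by Caffarelli, Kohn and Nirenberg \cite{CKN}, but one that is uniform in the hyperviscosity and tolerates a rough perturbation. The iteration below is of the kind used in \cite{Kukavica}.

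\begin{lemma}\label{lem:CKN}
Let $v,\zeta$ be continuous divergence-free fields on $Q=[-4,1]\times B_8$, and let $b=v+\zeta$. Assume that $\partial_tv$, $Lv$ and $\nabla P$ are locally square integrable, and that
\begin{equation}\label{eq:local}
\partial_tv+Lv+\dv(b\otimes b)+\nabla P=0 .
\end{equation}
If $\epsilon$ is small and
\[
\|b\|_{L^2_tL^4_y(Q)}+\|P\|_{L^1_tL^2_y(Q)}+\|\zeta\|_{L^\infty_tC^s_y(Q)}\le\epsilon,
\]
then $\sup_{0\le t\le1}\|b_t\|_{C^s(B_2)}\lesssim\epsilon$.
\end{lemma}

\begin{proof}
For a test function $\varphi\ge0$ with compact support in space,
\begin{multline}\label{eq:LEI}
\frac12\frac d{dt}\int\varphi|v|^2+\int\varphi|\nabla v|^2+hH_\varphi\\
=\frac12\int(\partial_t\varphi+\Delta\varphi)|v|^2+\int\Big(\frac12|v|^2b+Pv\Big)\cdot\nabla\varphi+\int\zeta\cdot(b\cdot\nabla)(\varphi v),
\end{multline}
where
\[
H_\varphi=\int\varphi|\Delta v|^2-2\int\partial_i\partial_k\varphi\;\partial_iv\cdot\partial_kv+\frac12\int(\Delta^2\varphi)|v|^2 .
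\]

\emph{Step 1: the unit scale.} Take $\varphi=\chi^4$, where $\chi$ equals one on $[-3,1]\times B_7$ and vanishes near the parabolic boundary of $Q$. We have $|\nabla^2\varphi|\lesssim\chi^2$, and
\[
\int\chi^2|\nabla v|^2\le\|\chi^2\Delta v\|_{L^2}\|v\|_{L^2}+C\|v\|_{L^2}^2 .
\]
So $H_\varphi\ge-C\|v\|_{L^2}^2$. The second term on the right of \eqref{eq:LEI} is at most
\[
C\|\chi^2v\|_{L^2}\big(\|v\|_{L^4}\|b\|_{L^4}+\|P\|_{L^2}\big).
\]
The third is at most $\frac12\int\varphi|\nabla v|^2+C\|b\|_{L^2}^2+C\|v\|_{L^2}^2$. Integrating in time, we find
\[
\|v\|_{L^\infty_tL^2_y}+\|\nabla v\|_{L^2_{t,y}}\lesssim\epsilon\qquad\text{on }[-3,1]\times B_7 .
\]

\emph{Step 2: scales between $\sqrt h$ and $1$.} Fix $(t_0,y_0)\in[-2,1]\times B_6$. For $r\le1$ put $v_r(t,y)=v(t_0+r^2t,y_0+ry)$, define $b_r$ in the same way, and put $P_r(t,y)=rP(t_0+r^2t,y_0+ry)$. On $Q_1$, where $Q_\delta=[-\delta^2,0]\times B_\delta$, these solve
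\begin{equation}\label{eq:rescaledlocal}
\partial_tv_r+(-\Delta+hr^{-2}\Delta^2)v_r+r\dv(b_r\otimes b_r)+\nabla P_r=0 .
\end{equation}
Define
\[
E(r)=\epsilon+\|v_r\|_{L^\infty_tL^2_y(Q_1)}+\|\nabla v_r\|_{L^2(Q_1)},\qquad D(r)=\Big\|P_r-\fint_{B_1}P_r\Big\|_{L^1_tL^2_y(Q_1)} .
\]
Then $\|b_r\|_{L^2_tL^4_y(Q_1)}\lesssim E(r)$. We claim that, for $0<\delta<1/4$ and with $C_0$ independent of $\delta$,
\begin{align}
D(\delta r)&\le C_0D(r)+C_\delta\,rE(r)^2,\label{eq:Dstep}\\
E(\delta r)^2&\le C_0E(r)^2+C_\delta\big(hr^{-2}E(r)^2+rE(r)^3+D(r)E(r)\big).\label{eq:Estep}
\end{align}

For \eqref{eq:Dstep}, write $P_r$ as the sum of $r(-\Delta)^{-1}\dv\dv(\mathbf 1_{B_1}b_r\otimes b_r)$ and a function harmonic in $B_1$. The first part has $L^2$ norm at most $Cr\|b_r\|_{L^4(B_1)}^2$. For the harmonic part, the $L^2$ oscillation on $B_\delta$ is at most $C\delta^{1+d/2}$ times that on $B_1$. This is exactly the normalizing factor in $D(\delta r)$.

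For \eqref{eq:Estep}, use the identity \eqref{eq:LEI} for the equation \eqref{eq:rescaledlocal}. Let $\varphi$ be the heat kernel at $(\delta^2-t,y)$, multiplied by a cutoff that equals one on $Q_{1/2}$ and vanishes near the parabolic boundary of $Q_1$. Then $\varphi\gtrsim\delta^{-d}$ on $Q_\delta$, and $|\partial_t\varphi+\Delta\varphi|\lesssim1$ uniformly in $\delta$. All derivatives of $\varphi$ are bounded in terms of $\delta$. The remaining terms are estimated by H\"older's inequality, after subtracting the mean of $P_r$. This proves the claim.

Put $\Psi=E+C_\delta D$. Since $C_\delta DE\le E^2+C_\delta^2D^2$, we get
\[
\Psi(\delta r)\le\Big(C_1+C_\delta'\big(\sqrt h/r+\sqrt{r\Psi(r)}+r\Psi(r)\big)\Big)\Psi(r),
\]
with $C_1$ independent of $\delta$. Fix $\delta$ so that $C_1+1\le\delta^{-1/8}$. By Step 1, $\Psi(1)\lesssim\epsilon$. For small $\epsilon$, induction gives $\Psi(r)\lesssim\epsilon r^{-1/8}$ for $r=\delta^n$, as long as $r\ge C\sqrt h$. At the cost of a constant, it follows that
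\begin{equation}\label{eq:Morrey}
\fint_{B_r(y_0)}|b_{t_0}|^2\lesssim\epsilon^2r^{-1/4}\qquad\text{for }\sqrt h\le r\le1 .
\end{equation}

\emph{Step 3: scales below $\sqrt h$.} If $h>0$, consider \eqref{eq:rescaledlocal} with $r=\sqrt h$. Its linear part is $-\Delta+\Delta^2$. With $N=\epsilon r^{-1/8}$ we have $\|b_r\|_{L^\infty_tL^2_y(Q_1)}\lesssim N$ and $rN\le1$.

For this linear part, \eqref{eq:Stokes} shows that $\cS$ maps $L^\infty_tL^1_y$ to $L^\infty_tL^4_y$, and $L^\infty_tL^2_y$ to $L^\infty_{t,y}$. Lemma \ref{lem:localize} then gives $\|b_r\|_{L^\infty_tL^4_y(Q_{1/2})}\lesssim N$. A second application gives $|b_r|\lesssim N$ on $Q_{1/4}$. So \eqref{eq:Morrey} holds for all $r\le1$ when $(t_0,y_0)\in[-2,1]\times B_5$.

\emph{Step 4: bootstrap.} For $\chi\in C_c^\infty(B_4)$, \eqref{eq:Morrey} gives $\|\Delta_j(\chi\,b\otimes b)\|_{L^\infty}\lesssim\epsilon^22^{j/4}$ on $[-2,1]$. By \eqref{eq:Stokes} and Lemma \ref{lem:localize}, $v$ is bounded by $C\epsilon$ in $L^\infty_tC^{3/4}$ on a slightly smaller cylinder. In the same way, a bound for $b$ in $L^\infty_tC^a$, with $a$ not an integer, yields one for $v$ in $L^\infty_tC^{a+1}$. After finitely many steps, $b=v+\zeta$ is bounded by $C\epsilon$ in $L^\infty_tC^s$.
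\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:regular}]
Let $u$ be stationary on $[-4,1]$. Let $\dot X_t=J*u_t(X_t)$, with $X_{-4}$ uniform and independent of $(u,W)$. Since $J*u$ is divergence-free, each $X_t$ is uniform and independent of $(u,W)$. We may therefore take $x_0=X_0$.

Let $Z^X$ be the stochastic convolution of Lemma \ref{lem:convolution}, started at time $-4$. Put
\[
b=u_t(X_t+\cdot)-\dot X_t,\qquad\zeta=Z^X-\int JZ^X,\qquad v=b-\zeta .
\]
Then $\int Jv=0$. The stochastic integrals cancel, and $v$ solves \eqref{eq:local}, where $P$ differs from $p(t,X_t+\cdot)$ by an affine function. The qualitative hypotheses of Lemma \ref{lem:CKN} hold by parabolic regularity, since $b$ is continuous in $C^1$.

Testing \eqref{eq:local} with $J$ gives
\[
\Big|\int J\nabla P\Big|\lesssim\|v\|_{L^2(B_1)}+\|b\|_{L^2(B_1)}^2 .
\]
This controls the linear part of $P$. With a suitable choice of its additive constant,
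\[
\|P\|_{L^2(B_8)}\lesssim\inf_{a\ \mathrm{affine}}\|p(X_t+\cdot)-a\|_{L^2(B_8)}+\|v\|_{L^2(B_1)}+\|b\|_{L^2(B_1)}^2 .
\]
By \eqref{eq:A2} and Lemma \ref{lem:convolution}, the three norms in Lemma \ref{lem:CKN} have expectation $O(\theta)$. So, outside an event of probability $O(\theta/\epsilon)$, we have $\sup_{[0,1]}\|b_t\|_{C^s(B_2)}\le c\epsilon$, with $c$ as small a constant as we wish.

In that case $y_t=x_t-X_t$, which solves $\dot y=b_t(y)$ with $y_0=0$, stays in $B_1$. It remains to note that $U_t(y)=b_t(y_t+y)-b_t(y_t)$.
\end{proof}

\section{Exact control and ergodicity}\label{sec:control}

\subsection{A compactly supported parametrix}

Let $s'=\min(s,1/2)$. For a compactly supported matrix field $F$ put
\[
|F|_*=\|F\|_{\cC^s}+\sup_{t,y}|y|^{-1-s'}|F(t,y)| .
\]

\begin{lemma}\label{lem:parametrix}
For each $n\ge0$ there is a linear nonanticipative map $F\mapsto(\tilde w,q,e)$, which enlarges spatial supports by at most $2^{-n-2}$, such that
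\[
(\partial_t+L)\tilde w=\dv F+\nabla q+e,\qquad\dv\tilde w=0,\qquad\tilde w(0,\cdot)=0 .
\]
The field $\tilde w$ is continuous, and uniformly in $n$,
\[
\|\tilde w\|_{\cC^{s+1}}+\sup_t|\partial_t\tilde w(t,0)|+4^{-n}\|e\|_{\cC^{s+1}}\lesssim|F|_* .
\]
\end{lemma}

\begin{proof}
Let $k_j(t,\cdot)$ be the kernel of $(-\Delta)^{-1}e^{-tL}\Delta_j$. Let $\chi_n=\chi(2^n\cdot)$, where $\chi\in C_c^\infty(B_{1/4})$ equals one near the origin. Write $\star$ for convolution in space and in time from time $0$. Define
\[
\Phi=\sum_{j>n}(\chi_nk_j)\star\dv F,\qquad\tilde w=(\nabla\dv-\Delta)\Phi,
\]
\[
q=\dv(\partial_t+L)\Phi,\qquad e=-\Delta(\partial_t+L)\Phi-\dv F .
\]
The equations and the support property are immediate.

Put $r_n=\sum_{j>n}(1-\chi_n)k_j$. By \eqref{eq:kernel}, the $j$th term gains any power of $2^{n-j}$. Hence, for all $i\ge0$,
\begin{gather*}
\int_0^1\|\nabla^ir_n\|_{L^1}dt\lesssim2^{n(i-4)},\\
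\|\nabla^ir_n(0)\|_{L^1}+\int_0^1\|\nabla^i(\partial_t+L)r_n\|_{L^1}dt\lesssim2^{n(i-2)} .
\end{gather*}
With $\cS$ as in \eqref{eq:Stokes}, we have
\begin{align*}
\tilde w&=\Delta_{>n}\cS F-(\nabla\dv-\Delta)(r_n\star\dv F),\\
e&=-\Delta_{\le n}\dv F+\Delta(\partial_t+L)(r_n\star\dv F).
\end{align*}
The cases $i=3,4$ of the bounds on $r_n$, together with \eqref{eq:Stokes}, give the $\cC^{s+1}$ estimates for $\tilde w$ and $e$.

Finally, the $j$th term of $\tilde w$ has the form $\mathcal K_j\star F$, where
\[
|\mathcal K_j(0,y)|+\int_0^1|\partial_t\mathcal K_j(t,y)|\,dt\lesssim2^j\rho_j(y).
\]
Its time derivative at $y=0$ is therefore at most
\[
C2^j|F|_*\int\rho_j(y)|y|^{1+s'}dy\lesssim2^{-js'}|F|_* ,
\]
which is summable. Each term is continuous, and the series converges uniformly.
\end{proof}

\subsection{Construction of the control}

\begin{proof}[Proof of Proposition \ref{prop:control}]
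By cutting off vector potentials, choose divergence-free fields $\Xi_M,\Xi_1,\dots,\Xi_d\in C_c^\infty(B_{1/4})$. Near the origin, $\Xi_M$ equals $My$ and $\Xi_i$ equals the $i$th unit vector. Put
\[
\mathcal B(w)=V\otimes w+w\otimes V+\vartheta\,w\otimes w .
\]
Let $w_0=\tau\Xi_M$, and write $\bar w_n=w_0+\dots+w_n$ and $\bar w_{-1}=0$. Given $w_0,\dots,w_n$, apply Lemma \ref{lem:parametrix}, with index $n$, to
\[
F_n=\mathcal B(\bar w_{n-1})-\mathcal B(\bar w_n).
\]
This gives $(\tilde w_n,q_n,e_n)$. Then set
\[
w_{n+1}=\tilde w_n-c_n,\qquad c_n(t,y)=\sum_i\tilde w_n^i(t,0)\,\Xi_i(y).
\]

Every $w_n$ is divergence-free and vanishes at $y=0$. All supports lie in $B_{3/4}$, since $\frac14+\sum_n2^{-n-2}=\frac34$. As $V$ also vanishes at $y=0$,
\[
|F_n|_*\lesssim\big(\epsilon+\|\bar w_{n-1}\|_{\cC^{s+1}}+\|\bar w_n\|_{\cC^{s+1}}\big)\|w_n\|_{\cC^{s+1}},\qquad\|w_{n+1}\|_{\cC^{s+1}}\lesssim|F_n|_* .
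\]
For small $\epsilon$, induction gives $\|w_n\|_{\cC^{s+1}}\lesssim\tau(C\epsilon)^n$ and $|F_n|_*\lesssim\epsilon\tau(C\epsilon)^n$.

So $\bar w=\sum_nw_n$ converges, with $\|\bar w-w_0\|_{\cC^{s+1}}\lesssim\epsilon\tau$, and $\sum_nF_n=-\mathcal B(\bar w)$. Summing the equations gives
\[
(\partial_t+L)\bar w+\dv\mathcal B(\bar w)=\bar f+\nabla\bar q,\qquad\bar f=Lw_0+\sum_n\big(e_n-(\partial_t+L)c_n\big).
\]
By Lemma \ref{lem:parametrix}, $\|\bar f\|_{\cC^{s+1}}\lesssim\tau+\sum_n4^n|F_n|_*\lesssim\tau$. The fields $w=\vartheta\bar w$ and $f=\vartheta'\bar w+\vartheta\bar f$ have the required properties.
\end{proof}

\subsection{Ergodicity of the Lagrangian process}

No uniformity in the parameters is needed here. The control is a cutoff in time, as in the Bismut--Elworthy--Li formula.

\begin{proof}[Proof of Proposition \ref{prop:ergodic}]
Let $g(u,x)$ be a bounded invariant function. For each $T>0$, stationarity gives
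\begin{equation}\label{eq:invariant}
g(u_T,\phi^T(x))=g(u_0,x)\qquad\text{for a.e. }x,\text{ almost surely.}
\end{equation}
Fix a smooth mean-zero divergence-free field $\Xi$, and put $\vartheta_T=\vartheta(\cdot/T)$. Solve
\[
\partial_t\bar w+L\bar w+\Pi\dv(u\otimes\bar w+\bar w\otimes u+\vartheta_T\bar w\otimes\bar w)=0,\qquad\bar w_0=\Xi .
\]
Recall that $u$ is locally bounded in $C^s$. A contraction argument in $L^\infty_tC^s$, followed by \eqref{eq:Stokes}, shows the following almost surely. For all small $T$, the solution exists on $[0,T]$ and is bounded in $C^{s+1}\subset H^\alpha$, and $\sup_{[0,T]\times\T_K}|\bar w-\Xi|\to0$ as $T\to0$.

The field $u+\vartheta_T\bar w$ solves \eqref{eq:scaled} with the additional adapted force $\vartheta_T'\bar w$. It has the same endpoints $u_0$ and $u_T$ as $u$. Stop the force when $\|\bar w\|_{C^{s+1}}$ exceeds $n$, apply Girsanov's theorem, and let $n\to\infty$. This shows that \eqref{eq:invariant} also holds for the flow $\tilde\phi^t$ of $u+\vartheta_T\bar w$, almost surely on the event that $\bar w$ stays bounded in $C^{s+1}$ on $[0,T]$.

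Hence, for small rational $T$, the function $g(u_0,\cdot)$ is invariant under the volume-preserving map $\psi^T=(\phi^T)^{-1}\circ\tilde\phi^T$. From
\[
\frac d{dt}\big[(\phi^t)^{-1}\circ\tilde\phi^t\big]=\big(D\phi^t\big)^{-1}\vartheta_T(t)\,\bar w_t(\tilde\phi^t)
\]
we get $\psi^T=\mathrm{id}+T\Xi+o(T)$ uniformly. Letting $T\to0$ gives $\int g(u_0,x)\,\Xi\cdot\nabla\varphi\,dx=0$ for all smooth $\varphi$.

Take for $\Xi$ the sine and cosine shears along the coordinate directions. It follows that $\nabla_xg(u_0,\cdot)=0$. So $g$ is an invariant function of $u$ alone, and it is constant.
\end{proof}

\section{Vanishing hyperviscosity}

\begin{proof}[Proof of Corollary \ref{cor:limit}]
The rescaling of Section \ref{sec:outline} does not depend on $\eta$, so we keep those units. Constants in the compactness arguments may depend on $K$.

By \eqref{eq:A1}, the fields $u^n_t$ are bounded in $L^2(\Omega;H^{\gamma/2})$. By the equation, the time derivatives of $u^n-W^n$ are bounded in $L^1(\Omega\times[0,T];H^{-4})$. So the laws of $u^n$ are tight in $L^2_{\rm loc}([0,\infty);L^2)$, and every limit is a stationary martingale solution with $\eta=0$, as in \cite{FG}.

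The velocities $\dot x^n$, and $\dot Y^n_j$ for each fixed $j$, are bounded in $L^2(\Omega\times[0,T])$. So $x^n$ and $Y_j^n$ are tight in the space of continuous paths. By Skorokhod's theorem, we may pass to a subsequence and assume that all these objects converge almost surely.

For each fixed $i$, $\Delta_{\le i}u^n\to\Delta_{\le i}u$ in $L^2_{\rm loc}C^2$. Thus $\Delta_{\le i}u^n(x^n)$ and $\dot Y_j^n$ converge in $L^2_{\rm loc}$ to the corresponding expressions in $(u,x)$. Each $x^n_t$ is uniform and independent of $u^n$, and the same holds in the limit. So the high-frequency part of $u^n(x^n)$ is uniformly small in $L^2(\Omega\times[0,T])$, and $\dot x=u(x)$. This proves (i).

By \eqref{eq:Yj}, the tails $\sum_{j>i}Y_j^n$ tend to zero in probability as $i\to\infty$, uniformly in $n$, in the $p$-variation norm with $p=1/\kappa<2$. Hence $Y^n\to Y$ in probability in that norm. The solution of a linear Young equation depends continuously on its driver in $p$-variation for $p<2$ \cite{FV}. So $A^n\to A$ in probability, locally uniformly, and (ii) holds.

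The increments of $Y$ are stationary. By Fatou's lemma and Proposition \ref{prop:cocycle}, $\E\sup_{t\le1}\log|A_t|\lesssim1$. Kingman's theorem then gives the existence of $\lambda$ and the bound $\E\lambda\lesssim1$. The estimate \eqref{eq:finite} concerns a closed event and is uniform in $\eta$, so it passes to the limit. Therefore $\P(\lambda\ge c_1\tau^2)\ge3/5$. Since $\lambda\ge0$, we obtain $\E\lambda\gtrsim\tau_0^2$.
\end{proof}

\appendix
\section{Appendix: linear estimates}

\subsection{Kernel bounds}

Let $\ell(\xi)=|\xi|^2+h|\xi|^4$. Uniformly in $h$ and $t$, we have $|\nabla_\xi^ne^{-t\ell(\xi)}|\lesssim_n|\xi|^{-n}e^{-t\ell(\xi)/2}$. Let $a$ be a symbol that is smooth away from the origin and homogeneous of degree $n_0$. For $j\ge1$, integration by parts shows that the kernel $k$ of $a(D)e^{-tL}\Delta_j$ satisfies
\begin{equation}\label{eq:kernel}
|\partial_t^i\nabla^nk(t,y)|\lesssim_{i,n,N}\ell_j^i\,2^{j(n_0+n)}e^{-c\ell_jt}\,2^{jd}(1+2^j|y|)^{-N}.
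\end{equation}
The same holds with $\widetilde\Delta_j$ in place of $\Delta_j$. The kernel of $e^{-tL}\Pi\dv\Delta_0$ is $O((1+|y|)^{-d-1})$.

On a bounded time interval with left endpoint $t_0$, the Stokes solution operator therefore satisfies, for $j\ge0$ and $1\le p\le p'\le\infty$,
\begin{equation}\label{eq:Stokes}
\begin{gathered}
\cS F(t)=\int_{t_0}^te^{-(t-r)L}\Pi\dv F(r)\,dr,\\
\|\Delta_j\cS F\|_{L^\infty_tL^{p'}}\lesssim2^{j+jd(1/p-1/p')}\,\ell_j^{-1}\,\|\Delta_jF\|_{L^\infty_tL^p}.
\end{gathered}
\end{equation}
In particular $\cS$ is bounded on $L^\infty_tL^1$, and it gains one derivative in H\"older spaces of noninteger order.

\begin{lemma}\label{lem:localize}
Let $Q=[t_0,t_2]\times B_R$ and $Q'=[t_1,t_2]\times B_{R'}$, with $t_0<t_1$ and $R'<R$. Let $\chi\in C_c^\infty(B_R)$ equal one near $\overline B_{R'}$. Suppose that $\partial_tv+Lv+\nabla P=\dv F$ and $\dv v=0$ in $Q$. Then for every $n$, uniformly in $h\in[0,1]$,
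\[
\|v-\cS(\chi F)\|_{L^\infty_tC^n(Q')}\lesssim_n\|v\|_{L^\infty_tL^1(Q)}+\|F\|_{L^\infty_tL^1(Q)} .
\]
\end{lemma}

\begin{proof}
The field $g=v-\cS(\chi F)$ is bounded in $L^\infty_tL^1(Q)$ by the right side. Where $\chi=1$, it solves the homogeneous Stokes system. Applying $\nabla\dv-\Delta$ gives $(\partial_t+L)\Delta g=0$ there.

Let $\chi'(t,y)$ be a cutoff supported in that region, vanishing near $t_0$ and equal to one near $Q'$. Then
\[
\chi'\Delta g=H\star[\partial_t+L,\chi']\Delta g,
\]
where $H$ is the kernel of $e^{-tL}$. The commutator is a sum of spatial derivatives of smooth multiples of $g$, supported at a positive distance from $Q'$. By the symbol bounds above, $|\nabla^nH(t,y)|\lesssim_n1$ whenever $t+|y|\gtrsim1$. So $\Delta g$ is bounded in $L^\infty_tC^n$ near $Q'$ for every $n$. Interior elliptic regularity finishes the proof.
\end{proof}

\subsection{The stochastic convolution in a moving frame}

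\begin{lemma}\label{lem:convolution}
Let $X_t$ be a continuous adapted process on an interval $I$ of length at most $5$. Let $Z^X$ solve $dZ^X+LZ^Xdt=dW(t,X_t+\cdot)$, starting from zero. Then
\[
\E\sup_I\|Z^X_t\|_{C^s(B_8)}\lesssim\sigma .
\]
Moreover, for $j\ge1$, the process $Y_j''(t)=\int^t\nabla\Delta_jZ^X_r(0)\,dr$ satisfies $\E[Y_j'']_\kappa^2\lesssim\sigma^22^{-2j(\beta-\gamma)}$.
\end{lemma}

\begin{proof}
We have
\[
\nabla^n\Delta_jZ^X_t(y)=\sum_mq_m\int^te^{-(t-r)\ell(\xi_m)}(\nabla^n\Delta_j\e_m)(X_r+y)\,dW_r^m .
\]
The integrands are bounded independently of $X$. By \eqref{eq:spectrum} and the Burkholder--Davis--Gundy inequality, every moment norm of this variable is $O(\sigma2^{j(n-\beta)})$. The moment norms of its increments are
\[
O\big(\sigma2^{j(n+1-\beta)}(|t-t'|^{1/2}+|y-y'|)\big).
\]
Interpolate between these two bounds and apply Kolmogorov's criterion with a high moment. For every $\delta>0$ we get
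\[
\E\sup_{I\times B_8}|\nabla^n\Delta_jZ^X|\lesssim_{n,\delta}\sigma2^{j(n-\beta+\delta)} .
\]
Interpolating in $n$ and summing over $j$, with $\delta<\beta-s$, proves the first assertion.

For $t'<t$, the increment $Y_j''(t)-Y_j''(t')$ is a stochastic integral whose quadratic variation is at most
\[
C\,2^{2j}\cdot\sigma^22^{2j(1-\beta)}\min\Big(\frac{|t-t'|^2}{\ell_j},\frac{|t-t'|}{\ell_j^2}\Big)\lesssim\sigma^22^{-2j(\beta-\gamma)}|t-t'|^{1+\gamma}.
\]
Since $\kappa<(1+\gamma)/2$, Kolmogorov's criterion gives the second assertion.
\end{proof}

\end{document}
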